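# Equivariant topological modular forms for lattice vertex algebras, and the absence of global anomalies in ten-dimensional heterotic strings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every positive-definite even unimodular lattice, we lift the character of the lattice vertex operator algebra to a twisted TMF class on the classifying space of its compact connected symmetry group. This proves the Borel-equivariant form of a conjecture of Tachikawa and Yamashita for these vertex algebras. We deduce that the Green–Schwarz mechanism cancels all global anomalies of the $\mathrm{Spin}(32)/\mathbb Z_2$ heterotic string, including for bundles without vector structure. We prove the same for the non-supersymmetric ten-dimensional heterotic strings with their faithfully acting gauge groups. The Stolz–Teichner conjecture is not assumed.

## 1. Introduction

### 1.1 The problem

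Let $G$ be a compact Lie group and $\tau\in H^4(BG;\mathbb Z)$. Write $\lambda=\frac12p_1$. Let $M(G,\tau)$ be the bordism spectrum of spin manifolds with a $G$-bundle and a trivialization of $\lambda-\tau$. These are the backgrounds of a heterotic string [D].

The chiral fermions of a ten-dimensional theory are given by a virtual real bundle $F$ on $B\mathrm{Spin}\times BG$. Following [FH, TY1], their anomaly is the homotopy class

$$\alpha(F):\ M(G,\tau)\longrightarrow M\mathrm{Spin}\wedge BG_+\xrightarrow{\ \mathrm{ABS}\cdot F\ }KO\xrightarrow{\ \gamma\ }\Sigma^{12}I_{\mathbb Z}.$$

Here ABS is the Atiyah–Bott–Shapiro orientation, $I_{\mathbb Z}$ is the Anderson dual of the sphere, and $\gamma$ induces an isomorphism on $\pi_{12}$. The equation $\alpha(F)=0$ says that the Green–Schwarz coupling cancels both the local anomaly and all global (Dai–Freed) anomalies.

### 1.2 Previous results

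Green and Schwarz [GS] cancelled the local anomaly. Witten [W], using a computation of Stong, cancelled the global anomaly for $E_8\times E_8$.

Debray [D] showed that the relevant bordism group has order 64 once the exchange of the two factors is included, and asked whether the anomaly vanishes. Basile, Debray, Delgado and Montero [BDDM] showed that it does. They also treated the $O(16)\times O(16)$ string for the covering group $\mathrm{Spin}(16)^2\rtimes\mathbb Z_2$, noting that a quotient of this group could have further anomalies.

Freed [F] treated the type I string in $KO$-theory, for bundles with vector structure. Kneißl [Kn] showed that $\Omega^{\rm Spin}_{11}(B(\mathrm{Spin}(32)/\mathbb Z_2))\neq0$.

Tachikawa and Yamashita [TY1] proved that all heterotic anomalies vanish *assuming the Stolz–Teichner conjecture*, which supplies a twisted TMF class for the internal conformal field theory. Yonekura [Y] gave a related physical argument.

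In [TY2], Tachikawa and Yamashita conjecture that every holomorphic vertex operator superalgebra with affine symmetry has such an equivariant class. For the $E_8$ theory they construct one that is equivariant for an $SU(2)$ subgroup. Without equivariance, Hopkins [Ho] showed that theta series lift to tmf. Gukov, Krushkal, Meier and Pei [GKMP] attach TMF classes to lattices and conjecture that these refine theta series. Twisted lifts for heterotic theories remain a hypothesis in recent work [LS].

### 1.3 New results

Let $L$ be a positive-definite even unimodular lattice of rank $r$, so $8\mid r$. Let $G_L$ be the compact connected Lie group with maximal torus $T=L_{\mathbb R}/L$ whose roots are the vectors of norm 2. For example, $G_{D_{16}^+}=\mathrm{Spin}(32)/\mathbb Z_2$.

For every compact connected group $G$, restriction is an isomorphism [He, Theorem 6]

$$H^4(BG;\mathbb Z)\cong H^4(BT;\mathbb Z)^{\rm Weyl}.\tag{1}$$

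Let $\tau_L\in H^4(BG_L;\mathbb Z)$ correspond to $\frac12(x,x)$.

The group $G_L$ acts on the lattice vertex algebra $\mathbb V_L=\bigoplus_m\mathbb V_m$, with $\mathbb V_1=\mathfrak g_L$. The invariant symmetric bilinear form makes each $\mathbb V_m$ a real representation. Using Bott periodicity, put

$$Z_L=q^{-r/8}\prod_{m\ge1}(1-q^m)^{-2r}\sum_{m\ge0}\mathbb V_m\,q^m\ \in\ KO((q))^{2r}(BG_L).$$

Let $\Phi:\mathrm{TMF}\to KO((q))$ be the $q$-expansion map. Twists by $H^4$ become canonically trivial after applying $\Phi$ (§2).

**Theorem A.**

(a) *For every $L$ there is a class $e_L\in \mathrm{TMF}^{2r+\tau_L}(BG_L)$ with $\Phi(e_L)=Z_L$.*

(b) *The same holds for $(G_L\times G_L)\rtimes\mathbb Z_2$ acting on $\mathbb V_{L\oplus L}=\mathbb V_L\otimes\mathbb V_L$. The twist $\tau_1+\tau_2$ is the transfer of $\tau_L$ on the first factor.*

There are nine ten-dimensional heterotic strings [BLTZ].

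* Two are supersymmetric, with $L=D_{16}^+$ or $E_8\oplus E_8$. Their fermions are $F=\mathfrak g+\overline T+8$, where $\overline T$ is the stable tangent bundle of rank zero.
* Six come from the odd unimodular lattices $J$ of rank 16 [LLS]. The even sublattice $J_0$ lies in two even unimodular lattices $L_\pm$. The connected gauge group $G_J$ acting faithfully on the spectrum has cocharacter lattice $J_0$ and the norm 2 vectors as roots. It maps to $G_{L_\pm}$. The twist is $\frac12(x,x)$, and $F=\mathfrak g_{L_+}-\mathfrak g_{L_-}$.
* The ninth, with $E_8$ at level two, is not chiral, so $F=0$.

For the $O(16)\times O(16)$ string, $L_+=E_8\oplus E_8$, $L_-=D_{16}^+$, $G_J=\mathrm{Spin}(16)^2/\mathbb Z_2$, and $F=(128,1)+(1,128)-(16,16)$. This theory also has a symmetry exchanging the factors. We let it act on $(16,16)$ as it does inside $\Lambda^2\mathbb R^{32}$, and we pull the twist back from $(E_8\times E_8)\rtimes\mathbb Z_2$.

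**Theorem B.** *The anomaly $\alpha(F)$ vanishes for:*

1. *the $\mathrm{Spin}(32)/\mathbb Z_2$ string;*
2. *the $(E_8\times E_8)\rtimes\mathbb Z_2$ string;*
3. *all six non-supersymmetric strings of rank 16, with gauge group $G_J$;*
4. *the $O(16)\times O(16)$ string with gauge group $(\mathrm{Spin}(16)^2/\mathbb Z_2)\rtimes\mathbb Z_2$.*

Case 2 recovers the answer of [BDDM] to Debray's question. To my knowledge, Theorem A is new, and cases 1, 3 and 4 had no unconditional proof.

Our equivariance is Borel equivariance, whereas [TY2] conjectures a genuine refinement. Spacetimes are spin. For the tachyonic strings we treat only the identity component of the gauge group.

### 1.4 Method

We first show that it suffices to construct $e_L$ after $K(2)$-localization at each prime $p$ (§3). On a subgroup $H$ with $\chi(G_L/H)$ prime to $p$, and after adding auxiliary fermions, we present the lattice theory as an orbifold of free fermions by a finite $p$-group (§4). Free fermions give an Euler class, and we form the orbifold by $K(2)$-local integration (§5). Transfers then remove the auxiliary choices (§6).

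Three ideas are borrowed. The fermionic description of the rank 16 lattices goes back to Gross, Harvey, Martinec and Rohm. Passing between lattices over $\mathbb Z[1/p]$ is Kneser's neighbour method. The link between orbifolds and $K(n)$-local duality appears in [Ga].

## 2. Twists and characters

### 2.1 Standard input

**(S1)** The string orientation $M\mathrm{String}\to\mathrm{TMF}$, the map $\Phi$, and the Witten orientation $M\mathrm{Spin}\to KO((q))$ form a commutative square of $E_\infty$-rings [AHR; HiL, Appendix A]. Here $KO((q))$ has the $E_\infty$-structure of a completed monoid algebra. The Witten Thom class of a spin bundle $V$ is its ABS Thom class times $\bigotimes_{m\geq1}\Lambda_{-q^m}(V-\operatorname{rk}V)$.

**(S2)** Let $MF_w$ denote the integral weakly holomorphic modular forms of weight $w$. The map $\pi_k\mathrm{TMF}\to MF_{k/2}$ has kernel and cokernel killed by 24. Also $\pi_{-21}\mathrm{TMF}=0$ [DFHH, TY1].

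**(S3)** Fix $p$ and put

$$R_1=L_{K(1)}\mathrm{TMF},\qquad R_2=KO((q))^\wedge_p,\qquad R_3=L_{K(1)}L_{K(2)}\mathrm{TMF}.$$

Then $\mathrm{TMF}^\wedge_p=R_1\times_{R_3}L_{K(2)}\mathrm{TMF}$, and $\pi_*R_1\to\pi_*R_2$ is injective.

For odd $p$, each $\pi_*R_i$ is even and torsion-free, and $\pi_*R_1\to\pi_*R_2$ is injective modulo $p$.

For $p=2$, the rings $\pi_0R_i$ are the 2-completions of $\mathbb Z[j^{\pm1}]$, $\mathbb Z((q))$ and $\mathbb Z((j))$. The first injects into the second modulo 2. For $|k|\le3$ we have $\pi_kR_i=\pi_0R_i\otimes\pi_kKO$, generated by powers of the Hopf map $\eta_H$.

These facts come from the construction of TMF and the $q$-expansion principle; see the chapters of Behrens and Hopkins in [DFHH]. The statements for $R_3$ follow from those for $R_1$ by completed flat base change, since $L_{K(2)}\mathrm{TMF}$ is the completion of TMF at the supersingular $j$-invariants.

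**(S4)** Let $\pi:Y\to X$ have $\pi$-finite fibres, and let $\mathcal F$ be a local system of $K(2)$-local spectra on $X$. There is an integration map $\int_\pi:\Gamma(Y;\pi^*\mathcal F)\to\Gamma(X;\mathcal F)$. It is natural in $\mathcal F$, respects composition and base change, and satisfies the projection formula. For a finite covering it is the usual transfer [HoL, CSY].

### 2.2 Twisted cohomology

The infinite loop map $B\mathrm{Spin}\to BGL_1(M\mathrm{String})$ factors through $\lambda:B\mathrm{Spin}\to K(\mathbb Z,4)$ [ABG]. So a map $\tau:X\to K(\mathbb Z,4)$ gives a local system $\mathcal L_\tau$ of invertible $M\mathrm{String}$-modules. For an $M\mathrm{String}$-module $R$ and a vector bundle $W$, set

$$R^{n+\tau+W}(X)=\pi_0\,\Gamma\big(X;\ \Sigma^nS^W\wedge\mathcal L_\tau\wedge_{M\mathrm{String}}R\big).$$

We use three formal properties.

* The spectrum $M(G,\tau)$ is the colimit of $\mathcal L_\tau^{-1}$ over $BG$. A class in $R^{n+\tau}(BG)$ therefore gives a map $M(G,\tau)\to\Sigma^nR$.
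* The system $\mathcal L_\tau$ becomes canonically trivial over $M\mathrm{Spin}$. By (S1), this identifies $KO((q))^{n+\tau}(X)$ with $KO((q))^n(X)$.
* If $V-W$ is spin of rank $n$, a homotopy $\lambda(V-W)\simeq\tau$ gives

$$R^{V}(X)\cong R^{n+\tau+W}(X).\tag{2}$$

If $R$ is a ring, the zero section $S^0\to S^V$ defines an Euler class $e(V)\in R^V(X)$.

### 2.3 Characters

For even $k$, let $G_k=-B_k/2k+\sum_{m\ge1}\sum_{d\mid m}d^{k-1}q^m$. Let $\eta$ be the Dedekind function. Put

$$\sigma_q(y)=\eta^{-3}\sum_{a\in\mathbb Z}(-1)^aq^{(a+1/2)^2/2}e^{(a+1/2)y},$$

$$\sigma(y)=e^{G_2y^2}\sigma_q(y)=y\exp\Big(-\sum_{k\ge4\text{ even}}\frac{2G_ky^k}{k!}\Big).$$

The string orientation extends rationally to an $E_\infty$-map $MSO\to\mathrm{TMF}_{\mathbb Q}$ with Euler class $\prod\sigma(x_i)$, where the $x_i$ are the Chern roots. For a TMF-module $R$, this trivializes all our oriented twists of $R_{\mathbb Q}$, compatibly with (2).

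Let $H$ be a compact Lie group and $a\in R^{n+\tau+W}(BH)$. Restrict $a$ to a maximal torus, pass to $R_{\mathbb Q}$, and apply this trivialization. The result is a power series with coefficients in $\pi_*R_{\mathbb Q}$, which we call the *character* $\operatorname{ch}(a)$. It is natural in $R$, and $\operatorname{ch}e(V)=\prod\sigma(x_i)$.

The Witten orientation has Euler class $\prod\sigma_q(x_i)$. Hence, for $R=KO((q))$, the character is $e^{2G_2\tau}$ times the ordinary Chern character. In particular,

$$\operatorname{ch}Z_L=\theta_L(x):=e^{G_2(x,x)}\,\eta^{-3r}\sum_{v\in L}q^{(v,v)/2}e^{(v,x)}.$$

By the transformation law of theta functions, the degree $k$ part of $\theta_L$ has modular coefficients of weight $k-r$. So $\theta_L$ has coefficients in $\pi_*\mathrm{TMF}_{\mathbb Q}$.

## 3. Reduction to the supersingular locus

**Proposition 3.1.** *Let $G$ be compact and connected, let $8\mid n$, and let $z\in KO((q))^{n+\tau}(BG)$. Suppose $\operatorname{ch}z$ is the $q$-expansion of a series $\theta$ with coefficients in $\pi_*\mathrm{TMF}_{\mathbb Q}$. Suppose that for every prime $p$ some class $y_p\in(L_{K(2)}\mathrm{TMF})^{n+\tau}(BG)$ has character $\theta$. Then $z$ lifts to $\mathrm{TMF}^{n+\tau}(BG)$.*

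Fix $p$, and let $Q$ be the cofibre of $\mathrm{TMF}_p^\wedge\to R_2\times L_{K(2)}\mathrm{TMF}$. By (S3) it is also the cofibre of $R_1\to R_2\times R_3$. So $Q$ is $K(1)$-local, and there is an exact sequence

$$0\to\pi_*R_3\to\pi_*Q\to\pi_*R_2/\pi_*R_1\to0.\tag{3}$$

**Lemma 3.2.** *The character map is injective on $Q^{n+\tau}(BG)$.*

*Proof.* **Untwisting.** The space $K(\mathbb Z,3)$ is $K(1)$-acyclic [AH], so $M\mathrm{String}\to M\mathrm{Spin}$ is a $K(1)$-equivalence. Hence $Q$ is a module over $L_{K(1)}M\mathrm{Spin}$, and the twist is trivial.

Call a spectrum $E$ *good* if $E^n(BG)\to (E_{\mathbb Q})^n(BT)$ is injective. We must show that $Q$ is good. Products and retracts of good spectra are good.

**K-theory.** The spectrum $KU_p$ is good. Indeed, restriction to $BT$ is split injective by holomorphic induction, and the Chern character is injective on $KU_p^0(BT)$.

The Atiyah–Segal completion theorem [AS] gives $KU_p^1(BG)=0$ and $KO_p^1(BG)=0$. The exact sequence

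$$KO_p^1(BG)\to KO_p^0(BG)\to KU_p^0(BG)$$

then shows that $KO_p$ is good.

A torsion-free $p$-complete group is the completed free module on any lift of a basis modulo $p$. Extending a basis shows that a completed sum of copies of $\mathbb Z_p$ is a summand of the product. So a completed wedge of copies of $KU$ or $KO$ is a retract of a product of copies of $KU_p$ or $KO_p$, and is good.

**Odd $p$.** By (3) and (S3), $\pi_*Q$ is even and torsion-free. Since $KU$ is a filtered colimit of finite spectra with even cells, $\pi_*(KU\wedge Q)$ is also even and torsion-free. Thus $Q'=L_{K(1)}(KU\wedge Q)$ is a completed wedge of copies of $KU$. It is good, and $Q'^{\,n-1}(BG)=0$.

The Adams operation fibre sequence $Q\to Q'\to Q'$ now shows that $Q^n(BG)$ injects into $Q'^{\,n}(BG)$. So $Q$ is good.

**The prime 2.** By (3) and (S3), $\pi_0Q$ is torsion-free, and $\pi_kQ=\pi_0Q\otimes\pi_kKO$ for $|k|\le3$.

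The splitting of [ABP] gives a map of spectra $KO_2\to L_{K(1)}M\mathrm{Spin}$ sending 1 to 1. So every element of $\pi_0Q$ extends to a map $KO_2\to Q$. A topological basis of $\pi_0Q$ gives a map $(\bigvee KO)^\wedge_2\to Q$ that is an isomorphism on $\pi_k$ for $|k|\le3$. Its cofibre $Q''$ has $\pi_kQ''=0$ for $-2\le k\le3$.

Let $Y=S/2\wedge S/\eta_H$, which has cells in dimensions $0,1,2,3$. Then $\pi_k(Q''\wedge Y)=0$ for $k=1,2$. There is a $v_1$-self map $\Sigma^2Y\to Y$ [DM], so the $K(1)$-local spectrum $Q''\wedge Y$ is 2-periodic. It is therefore zero. Since $K(1)_*Y\ne0$, it follows that $Q''=0$. So $Q$ is good. ∎

*Proof of Proposition 3.1.* The character of the pair $(z,y_p)$ comes from $\pi_*\mathrm{TMF}_{\mathbb Q}$. So the image of this pair in $Q^{n+\tau}(BG)$ has zero character, and vanishes by Lemma 3.2. Thus the $p$-completion of $z$ lifts to $\mathrm{TMF}_p^\wedge$, for every $p$.

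Let $C$ be the cofibre of $\Phi$. The image of $z$ in $C^{n+\tau}(BG)$ vanishes after each $p$-completion. It therefore comes from the fibre $C'=\mathrm{Map}(S\mathbb Q,C)$ of $C\to\prod_pC^\wedge_p$.

By (S2), up to torsion of bounded exponent, $\pi_kC$ is $\mathbb Z((q))/MF_{k/2}\cong\mathbb Z[[q]]$ when $4\mid k$, and zero otherwise. Hence $\operatorname{Hom}(\mathbb Q,\pi_kC)=0$ for all $k$, and $\operatorname{Ext}(\mathbb Q,\pi_kC)=0$ unless $4\mid k$.

So $C'$ is a rational TMF-module with homotopy in odd degrees. Since $H^*(BG;\mathbb Q)$ is even, $C'^{\,n+\tau}(BG)=0$. The obstruction to lifting $z$ vanishes. ∎

## 4. A free-fermion presentation at each prime

Fix $L$ and $p$, and write $G=G_L$ and $\tau=\tau_L$. Put $d=2$ if $p=2$, and $d=1$ otherwise. Then $p\nmid d+1$.

Let $H\subset G$ be a closed subgroup containing $T$, and let $I$ be a finite $\pi_0H$-set. We write

$$H'=U(d)^I\rtimes H,\qquad W=(\mathbb C^d)^I,\qquad\Lambda=L\oplus\mathbb Z^{d|I|},\qquad N=\operatorname{rk}\Lambda.$$

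The maximal torus of $H'$ is $T'=\Lambda_{\mathbb R}/\Lambda$. We write $x_L$ for the component of $x\in\Lambda_{\mathbb R}$ in $L_{\mathbb R}$.

**Proposition 4.1.** *One can choose $H$ and $I$, with $\chi(G/H)$ prime to $p$, together with:*

1. *a lattice $\Lambda_1\subset\Lambda_{\mathbb R}$ having an orthonormal basis $\epsilon_1,\dots,\epsilon_N$, such that $\Lambda_1[1/p]=\Lambda[1/p]$;*
2. *a finite covering homomorphism $\pi:\widetilde H\to H'$ with $\pi^{-1}(T')=\widetilde T:=\Lambda_{\mathbb R}/\Lambda'$, where $\Lambda'=\Lambda\cap\Lambda_1$;*
3. *an oriented real representation $V$ of $\widetilde H$ whose restriction to $\widetilde T$ is the sum of the complex characters $\epsilon_j$,*

*such that $V-W$ is spin and $\lambda(V-W)=\tau$ in $H^4(B\widetilde H;\mathbb Z)$.*

We need a standard consequence of strong approximation.

**Lemma 4.2.** *Suppose two positive-definite unimodular $\mathbb Z[1/p]$-lattices of rank at least 5 are rationally isometric. If $p$ is odd, suppose both contain a vector of norm 1. Then they are isometric.*

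*Proof.* They are isometric at every prime other than $p$ [OM, 92:1, 93:16]. Their local spinor norms contain all units [OM, 92:5, 93:20], so their genus is a single spinor genus. The rational form is isotropic at $p$, since its rank is at least 5. So the spinor genus is a single class [OM, 104:5]. ∎

*Proof of Proposition 4.1.*

**Step 1: the subgroup.** Choose a root subsystem $\Psi$ of $G$, one simple component at a time.

In $A_{k-1}$, write $k$ as a sum of powers $p^a$ according to its base $p$ expansion, and take one $A_{p^a-1}$ for each term. In $D_k$, take everything if $p=2$; otherwise make the preceding choice inside $A_{k-1}$. For the exceptional components use this table.

| Component (Weyl group order) | $p=2$ | $p=3$ | $p=5$ | $p=7$ | $p>7$ |
|---|---|---|---|---|---|
| $E_6$ ($2^7\cdot3^4\cdot5$) | $D_5$ | $A_2^3$ | $A_4$ | $\emptyset$ | $\emptyset$ |
| $E_7$ ($2^{10}\cdot3^4\cdot5\cdot7$) | $D_6A_1$ | $A_2^3\subset E_6$ | $A_4$ | $A_6$ | $\emptyset$ |
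| $E_8$ ($2^{14}\cdot3^5\cdot5^2\cdot7$) | $D_8$ | $A_2^4\subset E_6A_2$ | $A_4^2$ | $A_6$ | $\emptyset$ |

Let $H_0\supset T$ be the connected subgroup with roots $\Psi$. Its Weyl group has index prime to $p$, except that for $p=3$ each exceptional component contributes one factor of 3. We supply those factors as follows.

Fix an involution $\iota$ of $G$ that inverts $T$. For each subsystem of type $A$, we may parametrize the corresponding homomorphism $SU(k)\to G$ so that $\iota$ is complex conjugation.

Let $\mu_1,\mu_2,\mu_3$ be the weights of the standard representation of $SU(3)$. The roots of $E_6$ are those of $A_2^3$ and the vectors $\pm(\mu_i,\mu_j,\mu_k)$. The vectors indexed by even permutations of $(1,2,3)$ span an $A_2$. Those indexed by odd permutations span an orthogonal $A_2$.

The cyclic shift of the three factors rotates each of these two planes by a third of a turn, and fixes their orthogonal complement. It is therefore represented by the product $g$ of cyclic permutation matrices in the two corresponding commuting copies of $SU(3)$. We have $g^3=1$ and $\iota(g)=g$. We use $g$ to identify the three $SU(3)$ factors of $H_0$ that it permutes.

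For $p=3$, let $g_1,\dots,g_m$ be these elements, one for each exceptional component. For other primes put $m=0$. Set

$$\Pi=\langle g_1,\dots,g_m\rangle\cong(\mathbb Z/3)^m,\qquad H=H_0\rtimes\Pi.$$

Then $\chi(G/H)=|\mathrm{Weyl}(G)|/(|\mathrm{Weyl}(\Psi)|\,|\Pi|)$ is prime to $p$.

**Step 2: the lattice.** Let $I=I_0\sqcup I_1\sqcup\dots\sqcup I_m$. For $i\geq1$, the set $I_i$ has three elements, permuted cyclically by $g_i$ and fixed by the other generators. The set $I_0$ is large, of even size, and has trivial action.

Let $\Psi'$ be the root system of $H'$. It is $\Psi$ for odd $p$, and $\Psi\sqcup A_1^{|I|}$ for $p=2$. Let $P\subset\Lambda[1/p]$ be spanned by $\Psi'$ and the sum-zero sublattices of $\mathbb Z^{I_1},\dots,\mathbb Z^{I_m}$. All these pieces have $p$-power discriminant, so $P$ is unimodular over $\mathbb Z[1/p]$.

We define an isometric embedding $\phi:P\to\mathbb Z[1/p]^N$. On $\Psi'$, use the standard embeddings $A_{k-1}\subset\mathbb Z^k$ and $D_k\subset\mathbb Z^k$ in disjoint blocks of coordinates. For $p=2$, embed the auxiliary copies of $A_1$ in pairs as $D_2\subset\mathbb Z^2$. If $I_0$ is large enough, at least five coordinates are unused.

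Let $g_i$ act on $\mathbb Z^N$ by permuting the blocks of its three copies of $A_2$. Let $b_1,b_2,b_3$ be the sums of the coordinate vectors in those blocks. Send $(1,-1,0)\in\mathbb Z^{I_i}$ to $(b_1+b_2-2b_3)/3$, and extend cyclically. The three images have norm 2, have pairwise products $-1$, and are orthogonal to $\phi(\Psi')$. This defines $\phi$ and makes it $\Pi$-equivariant.

The group $\Pi$ acts trivially on $P^\perp$ and on $\phi(P)^\perp$. Both complements are unimodular of rank at least 5, and for odd $p$ both contain a vector of norm 1. They are rationally isometric by Witt cancellation, because $L_{\mathbb Q}\cong\mathbb Q^r$.

By Lemma 4.2, $\phi$ extends to a $\Pi$-equivariant isometry $\Lambda[1/p]\cong\mathbb Z[1/p]^N$. Put $\Lambda_1=\phi^{-1}(\mathbb Z^N)$.

**Step 3: the cover and the representation.** The lattice $\Lambda'=\Lambda\cap\Lambda_1$ is $\Pi$-stable and contains $\Psi'$. Let $\widetilde H_0$ be the connected cover of the identity component of $H'$ with cocharacter lattice $\Lambda'$. Put $\widetilde H=\widetilde H_0\rtimes\Pi$.

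The universal cover of $\widetilde H_0$ is a product of groups $SU(k)$, groups $\mathrm{Spin}(2k)$, and the vector space $(\Psi')^\perp$. Let the first two kinds of factor act on $V=\mathbb C^N$ by their standard representations in the chosen blocks. Let the last factor act diagonally through $\phi$.

These actions commute, since a vector in $\phi((\Psi')^\perp)$ is constant on each block of type $A$ and zero on each block of type $D$. They descend to $\widetilde H_0$ because $\phi(\Lambda')\subset\mathbb Z^N$. With the block permutations, they define a representation of $\widetilde H$.

**Step 4: the twist.** For $x\in\Lambda'$ we have

$$c_1(V)(x)\equiv(x,x)\equiv c_1(W)(x)\pmod 2,$$

since $L$ is even. Also $p_1(V)-p_1(W)=(x_L,x_L)$. So the last assertion of the proposition holds on $\widetilde T$. It holds on $\widetilde H_0$ by (1) and the surjectivity of $\pi_1\widetilde T\to\pi_1\widetilde H_0$.

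Now suppose $\Pi\ne1$. By transfer, $V-W$ is spin on $B\widetilde H$, and $\delta=\lambda(V-W)-\tau$ has order a power of 3.

Extend $\iota$ to $\widetilde H$, using complex conjugation on $U(1)^I$. It fixes $\Pi$ pointwise. It preserves $\tau$ and the real representations $V$ and $W$, so it fixes $\delta$. It acts by $-1$ on $\pi_1\widetilde H_0$, hence on $H^2(B\widetilde H_0;\mathbb Z)$ and $H^3(B\widetilde H_0;\mathbb Z)$.

Consider the Serre spectral sequence of $B\widetilde H\to B\Pi$. The class $\delta$ vanishes on the fibre. Its successive components in the 3-torsion groups $E_\infty^{1,3}$ and $E_\infty^{2,2}$ are both fixed and negated by $\iota$, so they vanish. Also $E_2^{3,1}=0$. Thus $\delta$ is pulled back from $B\Pi$, and it suffices to restrict to the subgroup $\Pi$.

Up to trivial summands, $V|_\Pi=\bigoplus_{i\geq1}3\,\mathbb C^{I_i}$ and $W|_\Pi=\bigoplus_{i\geq1}\mathbb C^{I_i}$. On the product of the $2m$ copies of $SU(3)$ used to define the $g_i$, equation (1) shows that $\tau$ is the sum of the classes $\lambda(\mathbb C^3)$. Therefore

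$$\tau|_\Pi=\sum_{i\geq1}2\lambda(\mathbb C^{I_i})=\lambda(V-W)|_\Pi.$$

So $\delta=0$. ∎

## 5. Forming the orbifold

Keep the data of Proposition 4.1, and let $R=L_{K(2)}\mathrm{TMF}$. The map $\pi:B\widetilde H\to BH'$ has fibre $B\mathcal K$, where $\mathcal K=\Lambda/\Lambda'$ is a finite $p$-group. By (2) and (S4), we may define

$$y'=\int_\pi e(V)\ \in\ R^{2r+\tau+W}(BH').$$

**Proposition 5.1.** *We have $\operatorname{ch}y'=\pm\,\theta_L(x_L)\operatorname{ch}e(W)$.*

Choose nonzero vectors $\xi_i\in\Lambda$ and integers $m_i$ with $\sum m_i(\xi_i,x)^2=(x,x)$. This is possible because $\Lambda=\Lambda^*$ and $2ab=(a+b)^2-a^2-b^2$. Put

$$D(x)=\prod_i\sigma((\xi_i,x))^{m_i},\qquad f=\frac{\operatorname{ch}e(V)}{D},\qquad h=\frac{\theta_L(x_L)\operatorname{ch}e(W)}{D}.$$

**Lemma 5.2.** *Let $q=e^{2\pi it}$ and $C=\mathbb C/2\pi i(\mathbb Z+t\mathbb Z)$. Then $f$ and $h$ are rational functions on $C\otimes\Lambda'$ and $C\otimes\Lambda$ respectively. Along the isogeny $C\otimes\Lambda'\to C\otimes\Lambda$,*

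$$\operatorname{Tr}f=\pm|\mathcal K|\,h,$$

*with a sign independent of $t$.*

*Proof.* Characteristic vectors of $\Lambda$ and $\Lambda_1$ agree modulo 2 as functions on $\Lambda'$. So their difference lies in $2(\Lambda')^*=2\Lambda+2\Lambda_1$. Hence the two lattices have a common characteristic vector $\kappa$.

For $c\in\Lambda\cup\Lambda_1$, put

$$\nu_c(x)=\frac{(-1)^{(c,c)}\,q^{(c+\kappa/2,\,c+\kappa/2)/2}\,e^{(c+\kappa/2,\,x)}}{\eta^{3N}\prod_i\sigma_q((\xi_i,x))^{m_i}}.$$

The factors involving $G_2$ cancel in $f$ and in $h$. Changing the characteristic vector changes a theta series of this form only by a sign. Therefore

$$f=\pm\sum_{c\in\Lambda_1}\nu_c,\qquad h=\pm\sum_{c\in\Lambda}\nu_c.$$

For integers $k,l$ we have

$$\sigma_q(y+2\pi i(k+tl))=(-1)^{k+l}q^{-l^2/2}e^{-ly}\sigma_q(y).$$

For $a,b\in\Lambda$ this gives

$$\nu_c(x+2\pi ib)=e^{2\pi i(c,b)}\nu_c(x),$$

$$\nu_c(x+2\pi ita)=\nu_{c+a}(x)\quad\text{if }a\in\Lambda'\text{ or }c\in\Lambda.$$

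These identities prove the periodicity of $f$ and $h$.

The trace is the sum of the translates by $2\pi i(b+ta)$, for $a,b\in\Lambda/\Lambda'$. Summing over $b$ kills the terms with $c\notin\Lambda^*=\Lambda$, and leaves $\pm|\mathcal K|\sum_{c\in\Lambda'}\nu_c$. Summing over $a$ then gives $\pm|\mathcal K|\sum_{c\in\Lambda}\nu_c$. ∎

*Proof of Proposition 5.1.* By base change we may compute the integral along $B\widetilde T\to BT'$.

Let $E$ be the Morava $E$-theory of a supersingular elliptic curve, with universal deformation $\mathcal C$ over $E_0$. The ring $\pi_*R_{\mathbb Q}$ injects into the product of the rings $\pi_*E_{\mathbb Q}$ over the supersingular curves. So it suffices to compute in each $E$. Choose an invariant differential on $\mathcal C$; this identifies all even homotopy groups of $E$ with $E_0$.

Put $A=E^0(BT')$ and $\widetilde A=E^0(B\widetilde T)$. These are the completed local rings of $\mathcal C\otimes\Lambda$ and $\mathcal C\otimes\Lambda'$ at the origins of their special fibres. The ring $\widetilde A$ is finite free over $A$. On both rings, the character is Taylor expansion in logarithmic coordinates, and is injective.

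**Step 1: integration is a normalized trace.** Write $Y=B\widetilde T$ and $X=BT'$. Then $Y\times_XY\simeq Y\times B\mathcal K$, and its $E^0$-cohomology is $\widetilde A\otimes_A\widetilde A$. The diagonal $\mathrm{diag}:Y\to Y\times_XY$ is the product of $Y$ with $*\to B\mathcal K$.

Write $\int_{\rm diag}1=\sum a_i\otimes b_i$. The diagonal is a section of the first projection, so (S4) gives

$$s=\sum a_i\int_\pi b_is\qquad\text{for all }s\in\widetilde A.$$

It follows that $\operatorname{Tr}_{\widetilde A/A}(s)=\int_\pi s\sum a_ib_i$. The pullback of the diagonal along itself is a trivial covering of degree $|\mathcal K|$, so $\sum a_ib_i=|\mathcal K|$. Hence

$$\int_\pi=|\mathcal K|^{-1}\operatorname{Tr}_{\widetilde A/A}.\tag{4}$$

**Step 2: a reference section.** Since $E$ is even and $BT'$ has even cells, our twists of $E$ over $BT'$ are trivializable. So $\mathcal N=E^{2r+\tau+W}(BT')$ is free of rank one over $A$, and twisted integration is (4) tensored with $\mathcal N$.

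Write the virtual representation $\sum m_i\xi_i$ of $T'$ as $U_+-U_-$. As in Step 4 of §4, the bundle $U_+-U_--W$ is spin with $\lambda=\tau$. By (2), the ratio $u=e(U_+)/e(U_-)$ is an element of $\mathcal N\otimes_A\operatorname{Frac}A$. Its character is $D$.

Write $e(V)=\tilde f\cdot\pi^*u$, with $\tilde f\in\operatorname{Frac}\widetilde A$. The expansion of $\tilde f$ is $f$. By (4), the image of $y'$ in $\mathcal N$ is

$$|\mathcal K|^{-1}\operatorname{Tr}(\tilde f)\,u.\tag{5}$$

**Step 3: computing the trace.** Let $k=\mathbb Q(c_4,c_6)\subset\operatorname{Frac}E_0$. The generic fibre of $\mathcal C$ and its differential are defined over $k$. Embed $k$ in $\mathbb C$. Lemma 5.2 applies to the resulting complex curve, since $f$ and $h$ scale in the same way when the differential is rescaled.

The expansions of $f$ and $h$ at the origin are ratios of power series over $k$. So these rational functions are fixed by $\operatorname{Aut}(\mathbb C/k)$, and are defined over $k$. The identity of Lemma 5.2 therefore holds over $k$, and hence over $\operatorname{Frac}E_0$. By injectivity of Taylor expansion, $\tilde f$ is the image of the rational function $f$ in $\operatorname{Frac}\widetilde A$.

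The isogeny $\mathcal C\otimes\Lambda'\to\mathcal C\otimes\Lambda$ is finite flat of $p$-power degree. Because the special fibre is supersingular, the only point above its origin is the origin. So the base change of the isogeny to $\operatorname{Spec}A$ is $\operatorname{Spec}\widetilde A$, and its trace agrees with $\operatorname{Tr}_{\widetilde A/A}$.

Thus (5) has character $\pm hD$, as required. ∎

## 6. Proof of Theorem A

**(a)** Fix $p$, and take $y'$ from §5. We first remove the auxiliary representation $W$.

Let $H$ act on $\mathbb P=(\mathbb{CP}^d)^I$ by permuting factors. The tangent bundles of the factors define a map $\mathbb P_{hH}\to BH'$ over $BH$. It pulls $W$ back to the vertical tangent bundle. Pull back $y'$ and apply the Pontryagin–Thom pushforward along $\mathbb P_{hH}\to BH$. This gives a class

$$y_H\in R^{2r+\tau}(BH).$$

By Proposition 5.1, the restriction of $y'$ to $BT\times BU(d)^I$ is rationally $\pm\theta_L\cdot e(W)$. Over $BT$ the $\mathbb P$-bundle is trivial, and the Euler class of $\mathbb P$ integrates to its Euler characteristic. So

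$$\operatorname{ch}y_H=\pm(d+1)^{|I|}\theta_L.$$

The series $\theta_L$ is Weyl invariant, and $H^*(BH;\mathbb Q)$ injects into $H^*(BT;\mathbb Q)$. Hence $y_H$ is rationally pulled back from $BG$. Its Becker–Gottlieb transfer to $BG$ therefore has character

$$\pm\chi(G/H)\,(d+1)^{|I|}\,\theta_L.$$

The integer factor is a $p$-adic unit. Dividing by it gives $y_p\in R^{2r+\tau}(BG)$ with character $\theta_L$.

This works at every prime. Proposition 3.1, applied to $z=Z_L$, now gives $e_L$.

**(b)** Let $\rho$ be the real regular representation of $\mathbb Z_2$. The spectrum TMF is an $E_\infty$-algebra over $M\mathrm{String}$, and $\tau\mapsto\mathcal L_\tau$ is an infinite loop map. So the external square of $e_L$ extends to a class in

$$\mathrm{TMF}^{(\tau_1+\tau_2)+2r\rho}\big(B((G\times G)\rtimes\mathbb Z_2)\big).$$

Give $2r\rho$ the spin structure whose ABS Thom class is the equivariant square of the Bott class. Since $16\mid2r$, we have $w_4(2r\rho)=0$, and hence $\lambda(2r\rho)=0$ in $H^4(B\mathbb Z_2;\mathbb Z)$. By (2), we obtain a class of degree $4r+\tau_1+\tau_2$.

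It remains to compute its image under $\Phi$. Write

$$Z_L=q^{-r/8}\bigotimes_m\mathrm{Sym}_{q^m}(\mathbb R^{2r})\cdot\sum_m\mathbb V_mq^m.$$

By (S1), the equivariant square in $KO((q))$ is the graded tensor square. With respect to the ABS Thom class, it is

$$q^{-r/4}\bigotimes_m\mathrm{Sym}_{q^m}(2r\rho)\cdot\Big(\sum_m\mathbb V_mq^m\Big)^{\otimes2}.$$

Passing to the Witten Thom class multiplies this by $\bigotimes_m\Lambda_{-q^m}(2r\rho-4r)$. The result is $Z_{L\oplus L}$, with $\mathbb Z_2$ exchanging the tensor factors. ∎

## 7. Proof of Theorem B

**Cases 1 and 2.** We apply the argument of [TY1] to the classes of Theorem A.

Let $\beta$ be the composite

$$\Sigma^{32}\mathrm{TMF}\xrightarrow{\ \Phi\ }\Sigma^{32}KO((q))\simeq KO((q))\xrightarrow{\ s\,\mapsto\,[q^0](\Delta s)\ }KO\xrightarrow{\ \gamma\ }\Sigma^{12}I_{\mathbb Z},$$

where $\Delta=\eta^{24}$. Since $\pi_{-21}\mathrm{TMF}=0$, the map $\beta$ is determined by its effect on $\pi_{-20}\mathrm{TMF}$. If $s$ has weight $-10$, then $\Delta s$ is a weakly holomorphic form of weight 2. Its constant term vanishes by the residue theorem. So $\beta=0$.

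Theorem A gives a map $M(G,\tau)\to\Sigma^{32}\mathrm{TMF}$. Its composite with $\Phi$ is the pullback from $M\mathrm{Spin}\wedge BG_+$ of

$$\mathrm{ABS}\cdot\bigotimes_m\mathrm{Sym}_{q^m}(\overline T)\cdot Z_L.$$

For rank 16,

$$\Delta\cdot\bigotimes_m\mathrm{Sym}_{q^m}(\overline T)\cdot Z_L=q^{-1}+(\mathfrak g+\overline T+8)+O(q).$$

So $\alpha(\mathfrak g+\overline T+8)$ factors through $\beta$, and vanishes.

**Case 3.** By (1), both homomorphisms $G_J\to G_{L_\pm}$ pull $\tau_{L_\pm}$ back to the twist of $G_J$. The anomaly is additive in $F$ and natural under such homomorphisms. We have

$$F=(\mathfrak g_{L_+}+\overline T+8)-(\mathfrak g_{L_-}+\overline T+8).$$

So cases 1 and 2 give $\alpha(F)=0$.

**Case 4.** Let $G=G_J\rtimes\langle s\rangle$, where $s$ exchanges the factors. There is an evident homomorphism $\rho_+:G\to(E_8\times E_8)\rtimes\mathbb Z_2$.

The matrix exchanging the summands of $\mathbb R^{16}\oplus\mathbb R^{16}$ has two lifts to $\mathrm{Spin}(32)$, both of order 2. Each defines a homomorphism $\rho_-:G\to\mathrm{Spin}(32)/\mathbb Z_2$, and both give the same action on $\mathfrak{so}(32)$. The argument of case 3 applies once we show that

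$$\delta=\rho_+^*(\tau_1+\tau_2)-\rho_-^*\tau_{L_-}$$

vanishes for one of the two lifts.

For either lift, $\delta$ vanishes on $G_J$. It also vanishes on $\langle s\rangle$. There the first term is a transfer from the trivial group, and the second is $\lambda(16\,\mathrm{sgn})$, which is zero because $w_4(16\,\mathrm{sgn})=0$.

The groups $H^k(BG_J;\mathbb Z)$ for $k=1,2,3$ are $0,0,\mathbb Z/2$. By the Serre spectral sequence, the classes in $H^4(BG;\mathbb Z)$ vanishing on both $G_J$ and $\langle s\rangle$ form a group of order at most 2. So it suffices to show that the two lifts give different classes.

The cocharacter $(\frac12,\dots,\frac12)\in J_0$ defines a circle commuting with $s$. The image of $S^1\times\langle s\rangle$ under $\rho_-$ lies in a maximal torus, which we identify with $\mathbb R^{16}/D_{16}^+$. The circle is not contractible in $\mathrm{Spin}(32)/\mathbb Z_2$, so its cocharacter $y$ has half-integral coordinates.

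Write $\rho_-(s)=v/2$, with $v\in D_{16}^+$. Let $a$ and $u$ generate $H^2(BS^1;\mathbb Z)$ and $H^2(B\langle s\rangle;\mathbb Z)$. The mixed term of $\rho_-^*\tau_{L_-}$ is $(y,v)\,au$, where $au$ has order 2.

Changing the lift adds $(2,0,\dots,0)$ to $v$, which changes $(y,v)$ by an odd integer. So the two classes $\delta$ differ, and one of them is zero. ∎
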